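\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.8in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{mydef}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\inv}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\RW}{\mathrm{RW}}
\newcommand{\EX}{\mathrm{EX}}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\emph{#1}}\ }

\title{A one-particle principle for convex $(\phi)$-entropy decay\\ of interchange and exclusion processes}
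\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We determine, up to universal factors, the rate of entropy dissipation for symmetric exchange dynamics on an arbitrary finite weighted graph. For the interchange process, the best constant in each convex Sobolev inequality is comparable to the best constant in the same inequality for a single random walk. This covers the modified logarithmic Sobolev inequality (MLSI) and all Beckner inequalities, and is an entropic counterpart of Aldous' spectral gap conjecture. For the exclusion process with $k\leq n/2$ particles on $n$ sites, the MLSI constant is comparable to the one-particle Beckner constant of exponent $1+1/\log_2(n/k)$. The same formula holds for any number of species, with $k$ the size of the rarest one, which answers a question of Salez. No assumption is made on degrees, weights or curvature. The proof associates to any law on configurations a family of random sets, indexed by the sites, to which the one-particle inequality can be applied.

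\tableofcontents

\section{Introduction}

Sharp estimates on entropy decay for conservative particle systems have mostly been obtained in mean field models. For the Bernoulli--Laplace model they follow from the martingale method \cite{GQ,Goel,BT}, from discrete Bochner identities \cite{CDP}, or from the coupling rates of Conforti \cite{Con}, which yield the whole family of convex Sobolev inequalities at once. The coupling approach has since been developed in \cite{Ped,Mun,CMS}. When the complete graph is replaced by an arbitrary network, one member of this family is fully understood: Caputo, Liggett and Richthammer \cite{CLR} proved Aldous' conjecture that the spectral gap is that of a single particle. In this article we show that, up to a universal factor, the same is true of all the other members.

\paragraph{Convex Sobolev inequalities}
Let $\cL$ generate an irreducible Markov chain on a finite set, with reversible measure $\inv$, semigroup $S_t$ and Dirichlet form $\cE(f,g)=-\inv(f\cL g)$. For a convex function $\phi$ and $f>0$ set $\cH^\phi(f)=\inv(\phi(f))-\phi(\inv(f))$. We call $\kappa_\phi$ the best constant in the \emph{convex Sobolev inequality}
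\begin{equation}\label{eq:csi}
\kappa_\phi\,\cH^\phi(f)\leq \cE(\phi'(f),f)\qquad\text{for all } f>0.
\end{equation}
Equivalently, $\kappa_\phi$ is the best rate in $\cH^\phi(S_tf)\leq e^{-\kappa_\phi t}\cH^\phi(f)$. As in \cite{Con}, we write $\kappa_\alpha$ when $\phi$ is
\[
\phi_1(a)=a\log a-a+1\qquad\text{or}\qquad \phi_\alpha(a)=\frac{a^\alpha-a}{\alpha-1}-a+1,\quad \alpha\in(1,2].
\]
Thus $\kappa_1$ is the MLSI constant, $\kappa_2$ is twice the spectral gap, and the intermediate values of $\alpha$ give the Beckner inequalities.

\paragraph{Exchange dynamics on a weighted graph}
Let $V$ be a set of $n$ sites with symmetric conductances $c_{xy}\geq0$. Let $\cA$ be a set of colours with multiplicities $(k_a)_{a\in\cA}$ summing to $n$, and let $\Omega$ be the set of $\sigma\in\cA^V$ in which each colour $a$ appears $k_a$ times. We compare the generators
\[
\cL^{\EX}f(\sigma)=\sum_{\{x,y\}}c_{xy}\big(f(\sigma^{xy})-f(\sigma)\big),\qquad
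\cL^{\RW}u(x)=\sum_{y}c_{xy}\big(u(y)-u(x)\big),
\]
where $\sigma^{xy}$ is $\sigma$ with the colours at $x$ and $y$ exchanged. Both are reversible for the uniform measure, and superscripts indicate which chain a constant refers to. With two colours $\cL^{\EX}$ generates the exclusion process, and with $n$ colours the interchange process.

The usual way to treat a general graph is to compare its Dirichlet form with that of the complete graph \cite{AK,HS,Sal}. This transfers the classical logarithmic Sobolev inequality, but it does not transfer MLSI, whose right hand side is not quadratic. Salez \cite[Question 2]{Sal} asked how sensitive $\kappa^{\EX}_1$ is to the choice of the multiplicities.

\paragraph{A probabilistic reduction to one particle}
Given a law $\nu$ on $\Omega$, we construct for each site $x$ a random set $\zeta_x\subseteq V$ with two properties. The relative entropy between the laws of $\zeta_x$ and $\zeta_y$ is at most a constant times the entropy production of $\nu$ along the pair $\{x,y\}$. Moreover, when the colour at $x$ is highly predictable from other sites, $\zeta_x$ has a good chance of being a small set containing $x$. The construction does not use the conductances. They enter only at the end, when the one-particle inequality is applied to the law of $\zeta_x$ as a function of $x$.

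Our results are as follows. Throughout, $\lesssim$ and $\asymp$ denote inequality and equality up to universal positive factors.
\begin{itemize}
\item For the interchange process on any weighted graph, Theorem \ref{thm:interchange} gives
\[
\kappa_\phi^{\EX}\asymp\kappa_\phi^{\RW}
\]
for every $\phi$ with $1/\phi''$ positive and concave, with factors that do not depend on $\phi$. The lower bound holds for all multiplicities. In particular, a coupling or curvature criterion for \eqref{eq:csi} only needs to be checked for one particle.
\item For arbitrary multiplicities with $k=\min_ak_a$, Theorem \ref{thm:exclusion} gives
\[
\kappa_1^{\EX}\asymp\kappa_\alpha^{\RW},\qquad \alpha=1+\frac1{\log_2(n/k)}.
\]
As the density $k/n$ grows from $1/n$ to $1/2$, the MLSI constant of the particle system runs through the Beckner constants of one particle, from MLSI to the Poincar\'e inequality. This answers Salez's question on every graph.
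\item Both results are sharp in situations where neither the spectral gap nor the classical logarithmic Sobolev constant has the right order. In section \ref{sec:examples} we give a graph with spectral gap of order one on which $\kappa_1^{\EX}\asymp\log\log(n/k)/\log(n/k)$ for $k\leq n/8$.
\end{itemize}

\paragraph{Organization}
Section \ref{sec:osc} reduces convex Sobolev inequalities to MLSI for functions of bounded oscillation. The random sets are constructed and analysed in section \ref{sec:sets}. Section \ref{sec:main} contains the main theorems and the examples. Three auxiliary results are proved in the appendix.

\section{Convex entropy decay and bounded oscillation}\label{sec:osc}

\subsection{Setup and main assumptions}

We work under the following hypotheses.
\begin{itemize}
\item[\textbf{(H0)}] The pairs with $c_{xy}>0$ form a connected graph on $V$. There are at least two colours, and $k=\min_ak_a\geq1$.
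\item[\textbf{(H1)}] $\phi\in C^2(0,\infty)$, the function $\phi''$ is positive and non increasing, and $w(a)=a\phi''(a)$ is non decreasing.
\end{itemize}

\begin{remark}
Hypothesis \textup{(H1)} holds if $1/\phi''$ is positive and concave, and in particular for all $\phi_\alpha$. For $\phi\in C^2$ with $\phi''>0$, it also follows from the assumption of \cite{Con} that $(a-b)(\phi'(a)-\phi'(b))$ is jointly convex. Indeed, expanding near the diagonal shows that $(a,v)\mapsto\phi''(a)v^2$ is convex, so that $1/\phi''(a)=\sup_v\{2v-\phi''(a)v^2\}$ is concave.
\end{remark}

We write $\KL(P\|P')$ for the relative entropy, and we set
\[
h(a|b)=a\log\frac ab-a+b,\qquad \Phi(a,b)=(a-b)\log\frac ab,\qquad \varrho(t)=\min\{t^2,|t|\}.
\]
We use freely that $\varrho(s+t)\leq4\varrho(s)+4\varrho(t)$, that $h(a\wedge1|b\wedge1)\leq h(a|b)$, and that $(\sqrt a-\sqrt b)^2\leq h(a|b)$. The last inequality can be reversed up to a universal factor when $a\leq e^{16}b$. The following elementary lemma is proved in the appendix.

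\begin{lemma}\label{lem:elem}
\begin{itemize}
\item[(i)] If $P\ll P'$ and $Z=\log(\mathrm dP/\mathrm dP')$, then $\bbE_P[\varrho(Z)]\leq e\,\KL(P\|P')$.
\item[(ii)] For $\mu,\mu',\mu''\in(0,1]$,
\[
h(\mu|\mu')\leq\varrho\big(\log(\mu/\mu')\big),\qquad h(\mu|\mu')\leq3h(\mu|\mu'')+2\varrho\big(\log(\mu''/\mu')\big).
\]
\end{itemize}
\end{lemma}

\subsection{MLSI for functions of bounded oscillation}

\begin{mydef}
For $\Lambda\in(0,\infty]$, let $\kappa[\Lambda]$ be the best constant in MLSI restricted to the functions $f>0$ with $\max f\leq e^\Lambda\min f$. For $\phi$ satisfying \textup{(H1)}, let
\[
\Lambda_\phi=\sup\{s>0:\ w(e^sa)\leq8w(a)\text{ for some }a>0\}.
\]
\end{mydef}

The function $\kappa[\cdot]$ is non increasing and $\kappa[\infty]=\kappa_1$. Since $w(a)/a$ is non increasing, $\Lambda_\phi\geq\log8$. For the Beckner family, $\Lambda_{\phi_\alpha}=\log8/(\alpha-1)$.

\begin{prop}\label{prop:osc}
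Consider a finite irreducible reversible chain with spectral gap $\lambda$. For all $\Lambda>0$ and all $\phi$ satisfying \textup{(H1)},
\[
\kappa[\Lambda]\leq2\lambda,\qquad\kappa[2\Lambda]\asymp\kappa[\Lambda],\qquad\kappa_\phi\asymp\kappa[\Lambda_\phi].
\]
\end{prop}

The proof is in the appendix. Up to the value of the constant, the proposition contains the theorem of Adamczak, Polaczyk and Strzelecki \cite{APS} that MLSI implies all Beckner inequalities. Both this proof and the next one slice functions along their level sets, a classical device for Sobolev inequalities \cite{BCLS}.

From now on $\lambda$ is the spectral gap of $\cL^{\RW}$. We will use the one-particle inequality in a form adapted to small sets. For $a,b\geq0$ and $\ell\geq1$ define
\[
\Theta_\ell(a,b)=\int_0^\ell(a-e^sb)_+\,\mathrm ds .
\]
This function is jointly convex and positively homogeneous, and it vanishes if $a\leq b$. If $a>b$ and $t=\log(a/b)\in(0,\infty]$, then
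\begin{equation}\label{eq:theta}
\tfrac12(a-b)(\ell\wedge t)\leq\Theta_\ell(a,b)\leq a\,\big(\ell\wedge\varrho(t)\big).
\end{equation}
The lower bound holds because the integrand is concave on $[0,\ell\wedge t]$. For the upper bound, the integrand is at most $a(1\wedge t)$ and vanishes beyond $t$.

\begin{lemma}\label{lem:small}
Let $1\leq\ell\leq\Lambda$ with $\ell$ finite, and let $\kappa=\kappa^{\RW}[\Lambda]$. For every $u:V\to[0,\infty)$ and every $S\subseteq V$ with $|S|\leq ne^{-\ell}$,
\[
\kappa\,\ell\sum_{x\in S}u_x\leq8\sum_{x,y}c_{xy}\Theta_\ell(u_x,u_y)+8\kappa\sum_{x\in V}u_x .
\]
\end{lemma}

\begin{proof}
For $t>0$ let $F_t=(u\vee t)\wedge te^\ell$ and let $\bar F_t$ be its average. By definition of $\kappa$,
\begin{equation}\label{eq:slice}
\kappa\sum_xh(F_t(x)|\bar F_t)\leq\sum_{\{x,y\}}c_{xy}\Phi(F_t(x),F_t(y)).
\end{equation}
We integrate this against $\mathrm dt/t$. Since $F_t(x)-t=\int_0^{u_x}\one_{\{t<v<te^\ell\}}\mathrm dv$,
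\[
\int_0^\infty(F_t(x)-t)\frac{\mathrm dt}t=\ell u_x,\qquad\int_0^\infty|F_t(x)-F_t(y)|\frac{\mathrm dt}t=\ell|u_x-u_y| .
\]
For $u_x\neq u_y$ we have $|\log(F_t(x)/F_t(y))|\leq\ell\wedge|\log(u_x/u_y)|$. By \eqref{eq:theta}, the right hand side of \eqref{eq:slice} therefore integrates to at most $2\ell\sum_{x,y}c_{xy}\Theta_\ell(u_x,u_y)$.

For the left hand side let $U_t=\{x\in S:u_x\geq te^{\ell/2}\}$. We use $h(a|b)\geq a\ell/2-be^{\ell/2}$ on $U_t$ and $h\geq0$ elsewhere. As $|U_t|\leq ne^{-\ell}$, this gives
\[
\sum_xh(F_t(x)|\bar F_t)\geq\frac\ell2\sum_{x\in U_t}F_t(x)-te^{\ell/2}|U_t|-e^{-\ell/2}\sum_x(F_t(x)-t).
\]
If $x\in S$ and $t\in[u_xe^{-\ell},u_xe^{-\ell/2}]$, then $x\in U_t$ and $F_t(x)=u_x$. Hence the first term integrates to at least $\frac{\ell^2}4\sum_Su_x$. The other two integrate to $\sum_Su_x$ and $\ell e^{-\ell/2}\sum_Vu_x$, and each of these is at most $\sum_Vu_x$. Multiplying by $4/\ell$ concludes the proof.
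\end{proof}

\section{From many particles to one}\label{sec:sets}

In this section $\inv$ is the uniform measure on $\Omega$ and $\nu=f\inv$ is a probability measure with $f>0$. Set $\nu^{xy}(\sigma)=\nu(\sigma^{xy})$ and
\[
J_{xy}=\KL(\nu\|\nu^{xy}),\qquad D_{xy}=\sum_\sigma\Big(\sqrt{\nu(\sigma)}-\sqrt{\nu^{xy}(\sigma)}\Big)^2,\qquad
\bar D_x=\frac1{n-1}\sum_{y\neq x}D_{xy},\qquad\bar D=\frac1n\sum_x\bar D_x .
\]
Then $D_{xy}\leq J_{xy}$, and the two sides of MLSI for $\cL^{\EX}$ are
\[
\cH^{\phi_1}(f)=\KL(\nu\|\inv),\qquad\cI:=\cE(\log f,f)=\sum_{\{x,y\}}c_{xy}J_{xy}.
\]
All error terms will be bounded by $\bar D$, which is in turn controlled by the following lemma.

\begin{lemma}\label{lem:meanfield}
We have $\lambda n\bar D\lesssim\sum_{\{x,y\}}c_{xy}D_{xy}$. In particular, $\kappa^{\RW}[\Lambda]\,n\bar D\lesssim\cI$ for all $\Lambda$.
\end{lemma}

A quadratic comparison of this form was conjectured by Hermon and Salez \cite{HS}, after Alon and Kozma \cite{AK} had obtained one in terms of the mixing time of the walk. We include a proof in the appendix.

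\subsection{Revealing the sites in random order}

As in the martingale method of Lu and Yau \cite{LY}, we start from the chain rule. For $A\subseteq V$, $z\notin A$ and $b\in\cA$, define the functions of $\sigma$
\[
p_z^A(b)=\nu(\sigma_z=b\,|\,\sigma_A),\qquad\bar p^A(b)=\frac1{n-|A|}\sum_{z\notin A}p_z^A(b).
\]
The number of sites outside $A$ with colour $b$ is determined by $\sigma_A$. Hence $\bar p^A(b)$ is the proportion of such sites, which is also $\inv(\sigma_z=b\,|\,\sigma_A)$.

Under $\bbP_x$, let $\sigma\sim\nu$ and let $A$ be the set of sites preceding $x$ in an independent uniform ordering of $V$. We write $\bbP=\frac1n\sum_x\bbP_x$, and $\bbE_x,\bbE$ for the corresponding expectations. The \emph{level} of $x$ is $L=L^A$, where
\[
L^A=\log\frac{p_x^A(\sigma_x)}{\bar p^A(\sigma_x)}\leq\log n .
\]

\begin{lemma}\label{lem:levels}
The following estimates hold.
\begin{itemize}
\item[(i)] $\bbP_x(L\geq1)\lesssim\bar D_x$.
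\item[(ii)] $\frac1n\KL(\nu\|\inv)\lesssim\bar D+\bbE[L;L\geq16]$.
\item[(iii)] $\bbE[(L-1-\log(n/k))_+]\lesssim\bar D$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $A\not\ni x$, a value $\eta$ of $\sigma_A$ and a colour $b$. The function $(\sqrt u-\sqrt v)^2$ is jointly convex and homogeneous, so
\begin{equation}\label{eq:hell}
\nu(\sigma_A=\eta)\Big(\sqrt{p_x^A(b)}-\sqrt{\bar p^A(b)}\Big)^2\leq\frac1{n-|A|}\sum_{z\notin A}\ \sum_{\sigma:\,\sigma_A=\eta,\,\sigma_x=b}\Big(\sqrt{\nu(\sigma)}-\sqrt{\nu^{xz}(\sigma)}\Big)^2 .
\end{equation}
Summing over $\eta,b$ and averaging over $A$, we get by symmetry
\[
\bbE_x\sum_b\Big(\sqrt{p_x^A(b)}-\sqrt{\bar p^A(b)}\Big)^2\leq\bar D_x .
\]
Since $u\leq7(\sqrt u-\sqrt v)^2$ for $u\geq ev$, this proves (i).

By the chain rule, $\frac1n\KL(\nu\|\inv)=\bbE[L]=\bbE\sum_bh(p_x^A(b)|\bar p^A(b))$. We have $h(u|v)\lesssim(\sqrt u-\sqrt v)^2$ for $u<e^{16}v$, and $h(u|v)\leq u\log(u/v)$ otherwise. This proves (ii).

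The random variable in (iii) is at most $\frac kn\one_{\{L\geq1\}}/\bar p^A(\sigma_x)$. Let $K=(n-|A|)\bar p^A(\sigma_x)$ be the number of sites outside $A$ with colour $\sigma_x$. By \eqref{eq:hell},
\[
\bbE_x\Big[\frac{\one_{\{L\geq1\}}}{\bar p^A(\sigma_x)}\Big]\leq7\sum_{z\neq x}\sum_\sigma\Big(\sqrt{\nu(\sigma)}-\sqrt{\nu^{xz}(\sigma)}\Big)^2\,\bbE_x\Big[\frac{\one_{\{z\notin A\}}}{K}\,\Big|\,\sigma\Big].
\]
Only terms with $\sigma_z\neq\sigma_x$ contribute. For these, given $\sigma$ and $K$, the site $z$ comes after $x$ with probability $K/(k_{\sigma_x}+1)$. The last conditional expectation is thus at most $1/k$, and (iii) follows.
\end{proof}

\subsection{The random sets}

Under $\bbP_x$ write $a=\sigma_x$, and for every $z\in V$ define
\[
r_z=\frac{p_z^{A\setminus z}(a)}{p_x^{A\setminus z}(a)},\qquad\psi_z=p_x^A(a)\,r_z,\qquad\bar r=\frac1n\sum_{z\in V}(r_z\wedge1).
\]
These numbers are positive and $r_x=1$. If $z\notin A$, then $\psi_z=p^A_z(a)$ is the conditional probability of finding the colour $a$ at $z$. The formula extends this profile to the sites that have already been revealed.

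\begin{mydef}
Let $T$ be independent of $(A,\sigma)$ with density $e^{-2|t|}$, and let $\theta=\log p_x^A(a)-T$. Given $(A,\sigma,\theta)$, let $N=(N_z)_{z\in V}$ be independent Poisson variables with means
\[
\mu_z=1\wedge(e^{-\theta}\psi_z)=1\wedge(e^Tr_z).
\]
We call $Q_x$ the law of $(A,\sigma,\theta,N)$. The random set attached to $x$ is $\zeta=\{z:N_z\geq1\}$.
\end{mydef}

To compare the sets attached to two sites $x\neq y$, let $\tau$ be the transposition of $x$ and $y$, and let $Q_y^\tau$ be the image of $Q_y$ under
\[
(A,\sigma,\theta,N)\mapsto(\tau A,\sigma^{xy},\theta,N).
\]
This map does not act on $N$, so $\zeta$ has the same law under $Q^\tau_y$ and $Q_y$. The next proposition is the central estimate of the article.

\begin{prop}\label{prop:stable}
For all $x\neq y$ we have $\KL(Q_x\|Q_y^\tau)\lesssim J_{xy}$.
\end{prop}

\begin{proof}
Let $q_z^W$ and $\psi_z'$ be defined as $p_z^W$ and $\psi_z$, with the same base site $x$ but with $\nu^{xy}$ in place of $\nu$. Under $Q_y^\tau$, the set $A$ has the same law as under $Q_x$, and $\sigma\sim\nu^{xy}$ is independent of it. Moreover $\theta=\log q_x^A(a)-T$, and $N_z$ has mean $\mu_z'=1\wedge(e^{-\theta}\psi'_{\tau z})$.

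All expectations in this proof are under $Q_x$. For $z\notin W$ set
\[
\delta_z^W=\log\frac{p_z^W(\sigma_z)}{q_z^W(\sigma_z)},\qquad\Delta(z,W)=\nu(\delta_z^W).
\]
The number $\Delta(z,W)$ is a term in a chain rule for $J_{xy}$, so it lies in $[0,J_{xy}]$. Lemma \ref{lem:elem}(i), applied conditionally on $\sigma_W$, gives
\begin{equation}\label{eq:rho}
\nu\big(\varrho(\delta_z^W)\big)\leq e\,\Delta(z,W)\leq e\,J_{xy}.
\end{equation}
Two translates by $s$ of the density $e^{-2|t|}$ have relative entropy $e^{-2|s|}-1+2|s|\leq4\varrho(s)$. Therefore
\[
\KL(Q_x\|Q_y^\tau)\leq J_{xy}+4\,\bbE_x\varrho(\delta_x^A)+\sum_z\bbE_xh(\mu_z|\mu_z'),
\]
and by \eqref{eq:rho} it remains to bound the last sum.

\step{Step 1: the sites $x$ and $y$.} The set $W=A\setminus y$ contains neither $x$ nor $y$, so $q_x^W=p_y^W$ and $q_y^W=p_x^W$. It follows that
\[
\psi_x=p_x^A(a),\qquad\psi_y=p_x^A(a)e^{-\delta_x^W},\qquad\psi_x'=q_x^A(a),\qquad\psi_y'=q_x^A(a)e^{\delta_x^W}.
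\]
Hence $\log(\psi_x/\psi_y')=\log(\psi_y/\psi_x')=\delta_x^A-\delta_x^W$. Truncating at $1$ does not increase the absolute value of a logarithmic ratio. By Lemma \ref{lem:elem}(ii) and \eqref{eq:rho}, the terms $z=x,y$ contribute $\lesssim J_{xy}$.

\step{Step 2: a site $z\notin\{x,y\}$.} Let $B=A\setminus z$ and write
\[
\psi_z=R_z\,p_z^B(a),\qquad\psi_z'=R_z'\,q_z^B(a),\qquad\text{where }\ R_z=\frac{p_x^A(a)}{p_x^B(a)},\quad R_z'=\frac{q_x^A(a)}{q_x^B(a)}.
\]
We apply Lemma \ref{lem:elem}(ii) with $\mu_z''=1\wedge(e^{-\theta}R_zq_z^B(a))$. As $e^{-\theta}R_z=e^T/p_x^B(a)$, we find
\[
h(\mu_z|\mu_z')\leq3e^T\,\frac{h(p_z^B(a)|q_z^B(a))}{p_x^B(a)}+2\varrho\Big(\log\frac{R_z}{R_z'}\Big).
\]
Given $A$ and $\sigma_B$, the colour $a$ has law $p_x^B$. Since $\bbE_xe^T=4/3$, the first term has expectation
\[
4\,\bbE_x\sum_bh(p_z^B(b)|q_z^B(b))=4\,\bbE_x\Delta(z,B).
\]
The second term vanishes if $z\notin A$. If $z\in A$, Bayes' formula gives $R_z=p_z^{B\cup x}(\sigma_z)/p_z^B(\sigma_z)$, and likewise for $R_z'$. Thus $\log(R_z/R_z')=\delta_z^{B\cup x}-\delta_z^B$, and \eqref{eq:rho} yields
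\begin{equation}\label{eq:onesite}
\bbE_xh(\mu_z|\mu_z')\lesssim\bbE_x\Delta(z,A\setminus z)+\bbE_x\Delta\big(z,(A\setminus z)\cup x\big).
\end{equation}

\step{Step 3: summation over $z$.} For $z\neq x$, the size of $A\setminus z$ is uniform in $\{0,\dots,n-2\}$, and given its size it is a uniform subset of $V\setminus\{x,z\}$. It therefore has the law of the set of predecessors of $z$ in a uniform ordering of $V\setminus x$. By the chain rule along this ordering, $\sum_{z\neq x}\bbE_x\Delta(z,A\setminus z)$ is the relative entropy between the marginals of $\nu$ and $\nu^{xy}$ on $V\setminus x$. In the same way, $\sum_{z\neq x}\bbE_x\Delta(z,(A\setminus z)\cup x)$ is their conditional relative entropy given $\sigma_x$. Both are at most $J_{xy}$, so summing \eqref{eq:onesite} concludes the proof.
\end{proof}

We now show that $\zeta$ is small when the level is high. If $T\in[0,1]$, then $\mu_x=1$ and $\sum_z\mu_z\leq en\bar r$. Since $n\bar r\geq1$, Markov's inequality for $\sum_{z\neq x}N_z$ gives
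\begin{equation}\label{eq:catch}
Q_x\big(x\in\zeta,\ |\zeta|\leq7n\bar r\,\big|\,A,\sigma\big)\geq\frac{1-e^{-2}}2\,(1-e^{-1})\Big(1-\frac e6\Big)\geq\frac18 .
\end{equation}
So it is enough to bound $\bar r$.

\begin{prop}\label{prop:size}
For all $x$ we have $\bbE_x[e^{L/2}\bar r;L\geq3]\lesssim\bar D_x$.
\end{prop}

\begin{proof}
We must show that $\sum_z\bbE_x[e^{L/2}(r_z\wedge1);L\geq3]\lesssim n\bar D_x$. As $e^{L/2}\leq\sqrt n$, Lemma \ref{lem:levels}(i) covers the term $z=x$. For $z\neq x$ we distinguish according to the size of $R_z=p_x^A(a)/p_x^{A\setminus z}(a)$.

\step{Step 1: sites with $R_z\leq e$.} The site $x$ lies outside $A$ and has colour $a$, so $\bar p^{A\setminus z}(a)\leq2\bar p^A(a)$. Thus $R_z\leq e$ implies $L\leq L^{A\setminus z}+2$. These sites therefore contribute at most $e\sum_{z\neq x}\bbE_xG(z,A\setminus z)$, where
\[
G(z,B)=\one_{\{L^B\geq1\}}\,e^{L^B/2}\,\frac{p_z^B(a)}{p_x^B(a)} .
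\]
For $B\subseteq V\setminus\{x,z\}$ we have $\bbP_x(A\setminus z=B)=\frac n{n-1-|B|}\bbP_x(A=B)$. If $L^B\geq1$, the average of $p_z^B(a)$ over the $n-1-|B|$ sites $z\notin B\cup x$ is at most $\bar p^B(a)=e^{-L^B}p_x^B(a)$. Hence
\[
\sum_{z\neq x}\bbE_xG(z,A\setminus z)\leq n\,\bbE_x[e^{-L/2};L\geq1]\lesssim n\bar D_x .
\]

\step{Step 2: a maximal inequality.} Let $z_1,\dots,z_{n-1}$ be a uniform ordering of $V\setminus x$, let $A_j=\{z_1,\dots,z_j\}$, and let $P$ be the joint law of this ordering and of an independent $\sigma\sim\nu$. Let $M$ be the first $j\geq0$ with $L^{A_j}\geq1$, with $M=\infty$ if there is none. We claim that
\begin{equation}\label{eq:max}
P(M<\infty)\leq7\bar D_x .
\end{equation}
Let $P'$ be the law obtained from $P$ by exchanging the colours at $x$ and $z_{n-1}$. We regard $M$ as a fixed function of the ordering and the configuration. Since $L^{A_{n-1}}=0$, its finite values are at most $n-2$. For $j\leq n-2$, the event $\{M=j\}$ depends only on $(z_1,\dots,z_j,\sigma_{A_j},\sigma_x)$. All these variables but $\sigma_x$ have the same joint law under $P$ and $P'$. The conditional probability of $\sigma_x=b$ is $p_x^{A_j}(b)$ under $P$, and it is the average of $p_z^{A_j}(b)$ over $z\notin A_j\cup x$ under $P'$. On $\{M=j\}$ the latter is at most $e^{-1}$ times the former.

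It follows that $P'(M<\infty)\leq e^{-1}P(M<\infty)$. On the other hand $\sum(\sqrt P-\sqrt{P'})^2=\bar D_x$, so that $\big(\sqrt{P(M<\infty)}-\sqrt{P'(M<\infty)}\big)^2\leq\bar D_x$. This proves \eqref{eq:max}.

\step{Step 3: sites with $R_z>e$.} Such sites belong to $A$. Let $Y_j=\log\big(p_x^{A_j}(a)/p_x^{A_{j-1}}(a)\big)$. The set $A$ has the law of $A_j$ with $j$ uniform in $\{0,\dots,n-1\}$, and $z_j$ is uniform in $A_j$ given $A_j$. Therefore
\[
\sum_{z\neq x}\bbP_x(R_z>e,\,L\geq3)=\sum_{j=1}^{n-1}\frac jn\,P(Y_j>1,\,L^{A_j}\geq3)\leq P(M<\infty)+\sum_{j=1}^{n-1}P(M<j,\,Y_j>1).
\]
By Bayes' formula, $Y_j$ is the logarithmic likelihood ratio at $\sigma_{z_j}$ between the laws $p_{z_j}^{A_{j-1}\cup x}$ and $p_{z_j}^{A_{j-1}}$. We apply Lemma \ref{lem:elem}(i) conditionally on the ordering, $\sigma_{A_{j-1}}$ and $\sigma_x$, which determine the event $\{M<j\}$. The last sum is then at most
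\[
e\sum_j\bbE_P[Y_j;M<j]=e\,\bbE_P\Big[\log\frac1{p_x^{A_M}(a)};M<\infty\Big]\leq e\log n\;P(M<\infty).
\]
Using $e^{L/2}\leq\sqrt n$ and \eqref{eq:max}, these sites contribute at most $7\sqrt n\,(1+e\log n)\bar D_x\lesssim n\bar D_x$.
\end{proof}

\subsection{Applying the one-particle inequality}

\begin{prop}\label{prop:transfer}
For all $\Lambda\in[1,\infty]$,
\[
\KL(\nu\|\inv)\lesssim\frac{\cI}{\kappa^{\RW}[\Lambda]}+n\,\bbE[(L-\Lambda)_+].
\]
\end{prop}

\begin{proof}
Let $\kappa=\kappa^{\RW}[\Lambda]$. Proposition \ref{prop:size} gives
\[
\bbE[L;L\geq16,\,\bar r>e^{-L/4}]\leq\bbE[Le^{L/4}\bar r;L\geq16]\lesssim\bar D .
\]
By Lemmas \ref{lem:meanfield} and \ref{lem:levels}(ii), it thus suffices to prove
\begin{equation}\label{eq:goal}
\kappa\,n\,\bbE[L\wedge\Lambda;\,L\geq16,\,\bar r\leq e^{-L/4}]\lesssim\cI+\kappa n\bar D .
\end{equation}
Let $\chi(t)=(1-2\,\mathrm{dist}(t,[1,2]))_+$. For $s\in\{16,32,64,\dots\}$ and $S\subseteq V$ set
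\[
\ell_s=\frac s8\wedge\Lambda,\qquad u_x^{s,S}=\bbE_{Q_x}\big[\chi(L/s)^2;\zeta=S\big].
\]
For a given $L$ there are at most three $s$ with $\chi(L/s)>0$, and there are none if $L\leq8$. We apply Lemma \ref{lem:small} to $u^{s,S}$ and $S$ with $\ell=\ell_s$, and sum over all $s$ and all $S$ with $|S|\leq ne^{-\ell_s}$. With Lemma \ref{lem:levels}(i), this gives
\begin{equation}\label{eq:summed}
\kappa\sum_s\ell_s\sum_xQ_x\big(s\leq L\leq2s,\ x\in\zeta,\ |\zeta|\leq ne^{-\ell_s}\big)\lesssim\sum_{x,y}c_{xy}\sum_{s,S}\Theta_{\ell_s}\big(u_x^{s,S},u_y^{s,S}\big)+\kappa n\bar D .
\end{equation}

\step{Step 1: the left hand side.} If $s\leq L\leq2s$ and $\bar r\leq e^{-L/4}$, then $\ell_s\geq(L\wedge\Lambda)/16$ and $7\bar r\leq e^{-s/8}\leq e^{-\ell_s}$. By \eqref{eq:catch}, the left hand side of \eqref{eq:summed} is at least $1/128$ times that of \eqref{eq:goal}.

\step{Step 2: the right hand side.} Fix $x\neq y$ and let $Z=\log(\mathrm dQ_x/\mathrm dQ_y^\tau)$. The change of variables defining $Q_y^\tau$ turns the level of $y$ into $\log(q_x^A(a)/\bar p^A(a))=L-\delta_x^A$. Write $\chi_s=\chi(L/s)$ and $\chi_s'=\chi((L-\delta_x^A)/s)$, so that
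\[
u_y^{s,S}=\bbE_{Q_x}\big[(\chi_s')^2e^{-Z};\zeta=S\big].
\]
By convexity and homogeneity of $\Theta_{\ell_s}$,
\[
\sum_S\Theta_{\ell_s}\big(u_x^{s,S},u_y^{s,S}\big)\leq\bbE_{Q_x}\Theta_{\ell_s}\big(\chi_s^2,(\chi_s')^2e^{-Z}\big).
\]
The integrand vanishes if $\chi_s=0$. Otherwise \eqref{eq:theta} bounds it, up to a universal factor, by
\[
\chi_s^2\,\varrho(Z)+\chi_s^2\Big(\ell_s\wedge\varrho\big(\log_+(\chi_s/\chi_s')\big)\Big)\leq\varrho(Z)+4\ell_s(\chi_s-\chi_s')^2 .
\]
In the last inequality we used $\chi_s\leq2(\chi_s-\chi_s')$ when $\chi_s'\leq\chi_s/2$, and $\log_+(\chi_s/\chi_s')\leq2|\chi_s-\chi_s'|/\chi_s$ otherwise. Next,
\[
\ell_s(\chi_s-\chi_s')^2\leq\min\{s,4(\delta_x^A)^2/s\}\leq4\varrho(\delta_x^A).
\]
At most three values of $s$ contribute. By Lemma \ref{lem:elem}(i), Proposition \ref{prop:stable} and \eqref{eq:rho},
\[
\sum_{s,S}\Theta_{\ell_s}\big(u_x^{s,S},u_y^{s,S}\big)\lesssim\bbE_{Q_x}\big[\varrho(Z)+\varrho(\delta_x^A)\big]\lesssim J_{xy}.
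\]
Inserting this in \eqref{eq:summed} proves \eqref{eq:goal}.
\end{proof}

\section{Interchange and exclusion processes}\label{sec:main}

\subsection{Convex Sobolev inequalities for the interchange process}

\begin{theorem}\label{thm:interchange}
There is a universal constant $c_0>0$ such that, under \textup{(H0)} and \textup{(H1)},
\[
\kappa_\phi^{\EX}\geq c_0\,\kappa_\phi^{\RW}.
\]
If $k=1$, and in particular for the interchange process, we also have $\kappa_\phi^{\EX}\leq\kappa_\phi^{\RW}$.
\end{theorem}

\paragraph{Relation to earlier work}
For $\phi=\phi_2$, equality holds by \cite{CLR}, a result that we do not use. On the complete graph the order of $\kappa_1^{\EX}$ is known from \cite{GQ,Goel,BT}, and \cite{CDP,Con} give explicit constants for the Bernoulli--Laplace model. We have not tried to optimize $c_0$. For general graphs, the bounds of \cite{AK,HS,Sal} pass through the classical logarithmic Sobolev inequality, which loses a factor $\log(n/k)$ in MLSI already on the complete graph. Caputo, M\"unch and Salez \cite{CMS} bound the entropy decay in terms of the meeting time of two walks, which can be much larger than $1/\kappa_1^{\RW}$. Bristiel and Caputo \cite{BC} raised the question of a one-particle principle for a different entropy constant, equivalent on graphs to the classical logarithmic Sobolev constant. Recent comparison results for mixing times and spectra are in \cite{HKS,Alon}.

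\begin{proof}[Proof of Theorem \ref{thm:interchange}]
Let $\Lambda=\Lambda_\phi\geq1$, and let $\nu=f\inv$ with $\max f\leq e^\Lambda\min f$. Then $\nu\leq e^\Lambda\nu^{xz}$ for all $x,z$. Hence $p_x^A\leq e^\Lambda p_z^A$ for $x,z\notin A$, and so $L\leq\Lambda$. Proposition \ref{prop:transfer} gives $\kappa^{\EX}[\Lambda]\gtrsim\kappa^{\RW}[\Lambda]$. The lower bound follows by applying Proposition \ref{prop:osc} to both chains.

If some colour appears only once, its position evolves according to $\cL^{\RW}$. Restricting \eqref{eq:csi} to functions of this position gives the upper bound.
\end{proof}

\subsection{MLSI at every density}

\begin{theorem}\label{thm:exclusion}
Assume \textup{(H0)} and let $\alpha=1+1/\log_2(n/k)\in(1,2]$. Then
\[
\kappa_1^{\EX}\asymp\kappa^{\RW}[\log(n/k)]\asymp\kappa_\alpha^{\RW}.
\]
\end{theorem}

\begin{proof}
We have $\log(n/k)\geq\log2$ and $\Lambda_{\phi_\alpha}=3\log(n/k)$. By Proposition \ref{prop:osc}, it is therefore enough to show
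\[
\kappa^{\RW}[1+\log(n/k)]\lesssim\kappa_1^{\EX}\leq4\,\kappa^{\RW}\big[\tfrac12\log(n/k)\big].
\]
The first inequality follows from Proposition \ref{prop:transfer} and Lemma \ref{lem:levels}(iii).

For the second one we restrict MLSI to functions of the set $\eta$ of sites carrying a rarest colour. We may thus take $\inv$ to be uniform on the subsets of $V$ of size $k$. Let $u>0$ have average $1$ and satisfy $\max u\leq\sqrt{n/k}\,\min u$. The numbers $\pi_x=\frac knu_x$ lie in $(0,3/4)$ and sum to $k$, so $\pi$ is in the relative interior of the convex hull of the indicators of $k$-subsets. The law of maximal entropy with these marginals then has the form
\[
\nu(\eta)\propto\prod_{x\in\eta}v_x,\qquad v_x>0,\qquad\nu(x\in\eta)=\pi_x .
\]
Maclaurin's inequality gives $\inv(\prod_{x\in\eta}u_x)\leq1$. By the variational formula for the entropy,
\[
\KL(\nu\|\inv)\geq\nu\Big(\sum_{x\in\eta}\log u_x\Big)=\frac kn\sum_xh(u_x|1).
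\]

On the other hand $J_{xy}=(\pi_x-\pi_y)\log(v_x/v_y)$. Suppose that $\pi_x\geq\pi_y$ and let $\pi_{xy}=\nu(x,y\in\eta)$. The elementary symmetric polynomials in $(v_z)_{z\neq x,y}$ satisfy Newton's inequality $e_{k-2}e_k\leq e_{k-1}^2$, which is equivalent to $\pi_{xy}\leq\pi_x\pi_y$. In particular $\pi_{xy}\leq\frac34\pi_y$, and
\[
\frac{v_x}{v_y}=\frac{\pi_x-\pi_{xy}}{\pi_y-\pi_{xy}}\leq1+4\,\frac{\pi_x-\pi_y}{\pi_y}\leq\Big(\frac{\pi_x}{\pi_y}\Big)^4 .
\]
Hence $J_{xy}\leq4\frac kn\Phi(u_x,u_y)$. Applying MLSI to $\nu$ gives $\kappa_1^{\EX}\sum_xh(u_x|1)\leq4\sum_{\{x,y\}}c_{xy}\Phi(u_x,u_y)$, as required.
\end{proof}

\subsection{Examples}\label{sec:examples}

\subsubsection{Products of stars and cliques}

The star with unit conductances and the clique on $m$ sites with conductances $1/m$ both have $\kappa_1^{\RW}\geq1$ and $\lambda\leq2$. The first bound follows from $\Phi(a,b)=h(a|b)+h(b|a)$, since $b\mapsto\sum_xh(u_x|b)$ is minimal at the average of $u$. Both bounds pass to Cartesian products by tensorization \cite{BT}. Proposition \ref{prop:osc} and Theorem \ref{thm:interchange} then give $\kappa_\phi^{\EX}\asymp1$ for the interchange process on any product of stars and cliques. This is uniform in $\phi$ and in the number and sizes of the factors.

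\subsubsection{A clique with pendant leaves}

Take the clique on $m$ sites with conductances $1/m$, and attach a leaf to each site by an edge of conductance $1$, so that $n=2m$. This graph reproduces the mechanism behind M\"unch's three point counterexample to the Peres--Tetali conjecture \cite{Mun}.

\begin{prop}
On this graph, for all multiplicities with $k\leq n/8$,
\[
\kappa_1^{\EX}\asymp\frac{\log\log(n/k)}{\log(n/k)} .
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm:exclusion}, it suffices to show that $\kappa^{\RW}[\Lambda]\asymp\log\Lambda/\Lambda$ for $2\leq\Lambda\leq\log n$. For the upper bound, let $u$ be $e^\Lambda$ at one leaf, $e^\Lambda/\Lambda$ at its neighbour, and $1$ elsewhere. Its average $\bar u$ is at most $3$, so $\sum_xh(u_x|\bar u)\gtrsim\Lambda e^\Lambda$, whereas $\sum c_{xy}\Phi(u_x,u_y)\lesssim e^\Lambda\log\Lambda$.

For the lower bound, let $\max u\leq e^\Lambda\min u$, let $b$ be the average of $u$ on the clique, and let $x'$ denote the leaf attached to $x$. By convexity, $\sum c_{xy}\Phi(u_x,u_y)$ is at least the sum over the clique of $\gamma_x=h(u_{x'}|u_x)+h(u_x|b)$. It is enough to check that $h(u_{x'}|b)\lesssim\gamma_x\Lambda/\log\Lambda$. Let $t=\log(u_{x'}/b)\leq\Lambda$. If $t\leq16$, then $h(u_{x'}|b)\lesssim(\sqrt{u_{x'}}-\sqrt b)^2\lesssim\gamma_x$. If $t>16$ there are two cases. When $u_x\leq u_{x'}/\sqrt t$ we have $h(u_{x'}|u_x)\gtrsim u_{x'}\log t$, and otherwise $h(u_x|b)\gtrsim u_{x'}\sqrt t$. In both cases $\gamma_x\gtrsim u_{x'}\log t$, while $h(u_{x'}|b)\leq u_{x'}t$.
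\end{proof}

The case $\Lambda=2$ shows that the spectral gap of this graph is of order one. Testing on the indicator of a leaf shows that the classical logarithmic Sobolev constant of the walk, and hence of the interchange process, is $O(1/\log n)$. The MLSI constant of the interchange process has order $\log\log n/\log n$, strictly between the two. The example also shows that changing the multiplicities can change $\kappa_1^{\EX}$ by an unbounded factor.

\section{Appendix}

\paragraph{Proof of Lemma \ref{lem:elem}}
\begin{proof}
(i) Let $g(t)=e^{-t}-1+t$. The ratio $g(t)/t^2=\int_0^1(1-s)e^{-st}\mathrm ds$ is decreasing, $g(t)/t$ is increasing on $(0,\infty)$, and $g(1)=1/e$. Thus $\varrho\leq eg$. Since $\bbE_Pe^{-Z}\leq1$, we have $\bbE_Pg(Z)\leq\KL(P\|P')$.

(ii) The first bound follows from $h(\mu|\mu')\leq\Phi(\mu,\mu')$ and $|\mu-\mu'|\leq1\wedge|\log(\mu/\mu')|$. For the second, let $t=\log(\mu''/\mu')$ and write
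\[
h(\mu|\mu')=h(\mu|\mu'')+h(\mu''|\mu')+(\mu-\mu'')t .
\]
We have $|(\mu-\mu'')t|\leq(\mu-\mu'')^2+\varrho(t)$. Finally $(\mu-\mu'')^2\leq2h(\mu|\mu'')$, because $\phi_1''\geq1$ on $(0,1]$.
\end{proof}

\paragraph{Proof of Proposition \ref{prop:osc}}
\begin{proof}
The bound $\kappa[\Lambda]\leq2\lambda$ follows by linearizing around constants. With $\bar f=\inv(f)$, we use the identities
\begin{equation}\label{eq:rep}
\cH^\phi(f)=\inv\Big(\int_{\bar f}^f(f-v)\,w(v)\frac{\mathrm dv}v\Big),\qquad\phi'(b)-\phi'(a)=\int_a^bw(v)\frac{\mathrm dv}v .
\end{equation}

\step{Step 1: upper bound on $\kappa_\phi$.} Suppose that $w(e^sa)\leq Kw(a)$ for some $a$. Any $f$ with $\max f\leq e^s\min f$ has a multiple with values in $[a,e^sa]$. MLSI is homogeneous and corresponds to $w=1$, so \eqref{eq:rep} gives
\begin{equation}\label{eq:flat}
\kappa_\phi\leq K\,\kappa[s].
\end{equation}
Taking $K=8$ and letting $s\uparrow\Lambda_\phi$, we get $\kappa_\phi\leq8\kappa[\Lambda_\phi]$.

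\step{Step 2: large values of $f$.} Let $\Lambda=\Lambda_\phi$, $\kappa=\kappa[2\Lambda]$ and $f>0$. Set $t_0=\bar f$ and $t_{j+1}=\inf\{t:w(t)\geq8w(t_j)\}$, and stop if $t_{j+1}=\infty$. Sums over $j$ include only the finite $t_j$. By (H1) and the definition of $\Lambda_\phi$,
\[
8t_j\leq t_{j+1}\leq e^\Lambda t_j,\qquad w(t_j)=8^jw(\bar f).
\]
The function $F_j=(f\vee t_j)\wedge e^{2\Lambda}t_j$ has mean at most $2t_j$, and $h(a|b)\geq\frac16a\log(a/t)$ whenever $a\geq8t$ and $b\leq2t$. Therefore $\inv(\Gamma)\leq6\sum_jw(t_j)\cH^{\phi_1}(F_j)$, where
\[
\Gamma=f\sum_jw(t_j)\log(f/t_j)\,\one_{\{8t_j\leq f\leq e^{2\Lambda}t_j\}} .
\]
Since $\sum_{j:t_j<v}w(t_j)\leq\frac87w(v)$, comparing edge by edge with \eqref{eq:rep} gives $\sum_jw(t_j)\cE(\log F_j,F_j)\leq\frac87\cE(\phi'(f),f)$. Hence
\begin{equation}\label{eq:gamma}
\kappa\,\inv(\Gamma)\lesssim\cE(\phi'(f),f).
\end{equation}

We claim that on $\{f\geq8\bar f\}$,
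\begin{equation}\label{eq:large}
w(\bar f)f\leq f\int_{\bar f}^fw(v)\frac{\mathrm dv}v\lesssim\Gamma .
\end{equation}
The first inequality is clear. Let $j^*$ be the last index with $8t_{j^*}\leq f$. Then $f<8t_{j^*+1}$, so $w(f)\leq64w(t_{j^*})$ and $f\leq e^{2\Lambda}t_{j^*}$. The integral in \eqref{eq:large} is thus at most $64\sum_{j\leq j^*}w(t_j)\log(f/t_j)$. Let $i\leq j^*$ be the first index with $f\leq e^{2\Lambda}t_i$. The terms with $j\geq i$ are those appearing in $\Gamma$. If $i>0$, then $\log(f/t_i)>\Lambda$, and $\log(f/t_j)\leq(2+i-j)\Lambda$ for $j<i$. The terms with $j<i$ therefore sum to at most a universal multiple of the term $j=i$. This proves \eqref{eq:large}.

\step{Step 3: small values of $f$.} On $\{f<8\bar f\}$, the integral in the first formula of \eqref{eq:rep} is at most $w(8\bar f)h(f|\bar f)\leq8\phi''(\bar f)(f-\bar f)^2$. With $F=f\wedge8\bar f$,
\[
\inv\big((f-\bar f)^2;f<8\bar f\big)\leq\mathrm{Var}_\inv(F)+\big(\inv(f-F)\big)^2\leq\mathrm{Var}_\inv(F)+\bar f\,\inv(f;f\geq8\bar f).
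\]
As $\phi''\geq\phi''(\bar f)/8$ on $(0,8\bar f]$, the Poincar\'e inequality gives $\lambda\phi''(\bar f)\mathrm{Var}_\inv(F)\leq8\cE(\phi'(f),f)$. Together with \eqref{eq:large}, this yields
\[
\cH^\phi(f)\lesssim\inv(\Gamma)+\lambda^{-1}\cE(\phi'(f),f).
\]
By \eqref{eq:gamma} and $\kappa\leq2\lambda$, we conclude that $\kappa_\phi\gtrsim\kappa[2\Lambda_\phi]$.

\step{Step 4: doubling.} If $\Lambda\leq2\log8$, then \eqref{eq:flat} for $\phi_2$ gives $\kappa[2\Lambda]\geq8^{-4}\,2\lambda\geq8^{-4}\kappa[\Lambda]$. For larger finite $\Lambda$ choose $\alpha=1+2\log8/\Lambda$, so that $2\Lambda_{\phi_\alpha}=\Lambda$. Then \eqref{eq:flat} and Step 3 give $\kappa[2\Lambda]\geq8^{-4}\kappa_\alpha\gtrsim\kappa[\Lambda]$. This proves $\kappa[2\Lambda]\asymp\kappa[\Lambda]$, and $\kappa_\phi\asymp\kappa[\Lambda_\phi]$ now follows from Steps 1 and 3.
\end{proof}

\paragraph{Proof of Lemma \ref{lem:meanfield}}
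\begin{proof}
For a real matrix $M$ let $|M|=(M^{\mathsf T}M)^{1/2}$, and let $\|M\|$ be the Hilbert--Schmidt norm. We use the inequality of Araki and Yamagami \cite{AY},
\[
\big\||M|-|M'|\big\|\leq\sqrt2\,\|M-M'\|,
\]
which applies to rectangular matrices after padding with zeros.

Set $d(x,y)=\sqrt{D_{xy}}$ and $d(x,x)=0$. The identity $(xz)=(xy)(yz)(xy)$ for distinct sites gives
\begin{equation}\label{eq:quasi}
d(x,z)\leq2d(x,y)+d(y,z).
\end{equation}
Order the pairs of distinct sites by increasing $d$, breaking ties in a fixed way. Let $\{x,x^*\}$ be the first pair containing $x$, and let $\varepsilon_x=d(x,x^*)$. These pairs form a forest, because the last pair on a cycle is not the first for either of its endpoints. We can thus partition $V=V_0\cup V_1$ so that $x$ and $x^*$ always lie in different parts.

Extend $\nu$ by zero to $\cA^V$. For $x\in V_0$, view $\sqrt\nu$ as a matrix $M_x$ with rows indexed by $\sigma_{V_0\setminus x}$ and columns by $(\sigma_x,\sigma_{V_1})$. The matrices $|M_x|$ are all indexed by the same set $\cA\times\cA^{V_1}$. For $y\in V_0$, up to a relabelling of its rows, $M_y$ is the matrix $M_x$ built from $\nu^{xy}$. Hence
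\begin{equation}\label{eq:upper}
\big\||M_x|-|M_y|\big\|\leq\sqrt2\,d(x,y).
\end{equation}
For $z\in V_1$, let $\Pi_z$ be the permutation matrix on $\cA\times\cA^{V_1}$ that exchanges the first coordinate with the coordinate $z$. Then $d(x,z)=\|M_x(\mathrm{Id}-\Pi_z)\|=\||M_x|(\mathrm{Id}-\Pi_z)\|$, and so $d(y,z)\leq d(x,z)+2\||M_x|-|M_y|\|$. Taking $z=x^*$ and using \eqref{eq:quasi}, we obtain for $x,y\in V_0$
\begin{equation}\label{eq:lower}
d(x,y)\leq3\varepsilon_x+2\big\||M_x|-|M_y|\big\| .
\end{equation}

Define $G_x=|M_x|$ for $x\in V_0$ and $G_x=|M_{x^*}|$ for $x\in V_1$. Note that $\varepsilon_{x^*}\leq\varepsilon_x\leq d(x,y)$ for all $y\neq x$. Therefore \eqref{eq:quasi}, \eqref{eq:upper} and \eqref{eq:lower} give, for all $x\neq y$ in $V$,
\[
\|G_x-G_y\|\lesssim d(x,y)\lesssim\|G_x-G_y\|+\varepsilon_x+\varepsilon_y .
\]
The Poincar\'e inequality for $\cL^{\RW}$, applied to each entry of $G$, gives $\frac\lambda n\sum_{x,y}\|G_x-G_y\|^2\lesssim\sum_{x,y}c_{xy}D_{xy}$. Applied to the indicator of $x$, it gives $\sum_{y\neq x}c_{xy}\geq\lambda/2$, whence $\lambda\sum_x\varepsilon_x^2\leq2\sum_{x,y}c_{xy}D_{xy}$. Combining these two bounds with the last display, we get $\frac\lambda n\sum_{x,y}D_{xy}\lesssim\sum_{x,y}c_{xy}D_{xy}$, which is the first claim. The second follows from $\kappa^{\RW}[\Lambda]\leq2\lambda$ and $D_{xy}\leq J_{xy}$.
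\end{proof}

\end{document}
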